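\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Conjecture}[theorem]{Conjecture}

\newcommand{\sA}{\mathscr{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbf{H}}

\begin{document}
\title[An inverse theorem for the quadratic Vinogradov system]{A Polynomial Inverse Theorem for the \\ Quadratic Vinogradov System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite set of integers has nearly the largest possible number of solutions to the quadratic Vinogradov system if and only if a large part of it lies in an arithmetic progression of the same size. Our bounds are polynomial and do not involve the diameter. For sets of real numbers we obtain a large subset with small doubling, and hence an almost quadratic lower bound for the product set.
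\end{abstract}

\maketitle

\section{Introduction}

For a finite set $A$ of real numbers and natural numbers $s,k$, let $J_{s,k}(A)$ count the solutions of the Vinogradov system
\[ x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j \quad (1\le j\le k) \]
with all variables in $A$. Thus $J_{2,1}(A)$ is the additive energy of $A$, and the theorems of Balog--Szemer\'edi--Gowers and Freiman describe the sets for which it is large in terms of generalised progressions. When $s>k(k+1)/2$, an arithmetic progression $A$ has $J_{s,k}(A)\gg_{s,k}|A|^{2s-k(k+1)/2}$, and one would like to know which other sets do as well. Mudgal \cite{Mu1} took the first step by proving an analogue of the Balog--Szemer\'edi--Gowers theorem for well-spaced sets of polynomial diameter. His theorem controls the sumsets of the associated points on the moment curve. It leaves open what $A$ looks like, and even whether $A$ has a large subset with small doubling.

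In this paper we settle the inverse problem for sets of integers when $k=2$. By the length of a progression we mean its number of terms. In our first three theorems, $C$ is an absolute constant.

\begin{theorem}\label{main}
Let $s\ge4$ and $0<\alpha\le1/2$, and let $A$ be a finite, non-empty set of integers such that $J_{s,2}(A)\ge\alpha|A|^{2s-3}$. Then there is an arithmetic progression $P$ of length $|A|$ with
\[ |A\cap P|\ge\alpha^{C}|A|. \]
\end{theorem}

Conversely, if $|P|=|A|$ and $|A\cap P|=\beta|A|$, then the Cauchy--Schwarz inequality gives $J_{s,2}(A)\ge s^{-2}\beta^{2s}|A|^{2s-3}$. Theorem \ref{main} is therefore a characterisation, up to the value of the exponent. The range of $s$ is best possible, since every set has $J_{3,2}(A)\ge|A|^3$. The conclusion is also much more rigid than in the linear case: if $M$ is large in terms of $n$, the set $\{u+Mv: 1\le u,v\le n\}$ has bounded doubling, but it meets every progression of length $n^2$ in at most $n$ points.

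We will deduce Theorem \ref{main} from a result of Freiman type. Write
\[ \sA_k=\{(a,a^2,\dots,a^k): a\in A\} \quad\text{and}\quad \sA=\sA_2, \]
and let $lX$ denote the $l$-fold sumset of a set $X$. We always have $|4\sA-4\sA|\gg|A|^3$, as we show in Lemma \ref{squeeze}.

\begin{theorem}\label{freiman}
Let $K\ge2$, and let $A$ be a finite, non-empty set of real numbers with $|4\sA-4\sA|\le K|A|^3$. Then $|A+A|\le K^C|A|$. If moreover $A\subseteq\Z$, then $A$ is covered by at most $K^C$ translates of an arithmetic progression of length $|A|$.
\end{theorem}

The second conclusion fails for real sets, as $\{u+v\sqrt2:1\le u,v\le n\}$ shows. The first conclusion is nevertheless enough to determine the size of the product set $AA$ and the quotient set $A/A$ almost exactly.

\begin{theorem}\label{real}
Let $s\ge4$, $\epsilon>0$ and $0<\alpha\le1/2$. Let $A\subseteq\R\setminus\{0\}$ be finite and non-empty, with $J_{s,2}(A)\ge\alpha|A|^{2s-3}$. Then there is $A'\subseteq A$ with $|A'|\gg_\epsilon\alpha^C|A|^{1-\epsilon}$ and $|A'+A'|\ll_\epsilon\alpha^{-C}|A|^{1+\epsilon}$. Furthermore,
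\[ \min(|AA|,|A/A|)\gg_\epsilon\alpha^C|A|^{2-\epsilon}. \]
\end{theorem}

For $k=2$, the exponents approached in \cite[Theorem 1.3]{Mu1} are $11/10$ for $AA$ and $6/5$ for $A/A$, and they require $s\ge6$ and restrictions on the spacing and diameter of $A$.

For $k\ge3$ we are not able to prove that extremal sets have small doubling. We can show that this is the only missing step towards an analogue of Theorem \ref{freiman}.

\begin{theorem}\label{higher}
Let $k\ge2$, $K\ge 2$ and $l=(k-1)2^k$. Suppose that a finite, non-empty set $A\subseteq\Z$ satisfies $|A+A|\le K|A|$ and $|l\sA_k-l\sA_k|\le K|A|^{k(k+1)/2}$. Then $A$ is covered by $K^{O_k(1)}$ translates of an arithmetic progression of length $|A|$.
\end{theorem}

We now comment on earlier work. Essentially sharp upper bounds for $J_{s,k}(A)$, with a loss depending on the diameter of $A$, are due to Bourgain, Demeter and Guth \cite{BDG} and to Wooley \cite{Wo}. For $k=2$, Mudgal \cite{Mu2} obtained estimates with no such dependence, and Cushman, Demeter and Wu \cite{CDW} recently proved the conjectured bound $J_{3,2}(A)\ll_\epsilon|A|^{3+\epsilon}$ for all real sets. For integers, a weak type estimate of Deng, Fan, Guo, Guo and Luo \cite{DFGGL} gives $J_{s,2}(A)\ll|A|^{2s-3}$ when $s\ge4$. Theorem \ref{main} improves this last bound by a power of $|A|$ whenever every progression of length $|A|$ contains a polynomially small proportion of $A$. Sets as in Theorem \ref{freiman} also give rise to near-extremal configurations for the Szemer\'edi--Trotter theorem. We refer to \cite{SS} for the inverse problem in that setting.

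The proof of Theorem \ref{freiman} has two parts, neither of which uses any form of Freiman's theorem. In the first, we show that many consecutive differences of $\sA$ form a planar set of small doubling. The slopes of these vectors lie in $A+A$. On the other hand, the slopes of a planar set of small doubling have very large iterated sumsets, unless the set lies on few vertical lines. This forces $A+A$ to be small. The argument builds on the squeezing method of Ruzsa, Shakan, Solymosi and Szemer\'edi \cite{RSSS}, and on the repeated differencing of Hanson, Roche-Newton and Rudnev \cite{HRR}.

In the second part, we show that the differences of $A$ behave like a ring modulo any one of them. A ring generated by $1$ has no proper subrings, and this eventually bounds the differences themselves. Here we adapt the closure argument of Bourgain, Katz and Tao \cite{BKT}, in forms close to those in \cite{GKZ,Ta}, and an entropy argument of Green, Manners and Tao \cite{GMT}.

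The paper is arranged as follows. We collect our tools in \S2. In \S3 we reduce Theorems \ref{main} and \ref{freiman} to two lemmas, which are proved in \S4 and \S5. Theorems \ref{real} and \ref{higher} are proved in \S6, together with a refined Strichartz inequality.

\section{Preliminaries}

Throughout, $K\ge2$. We write $U\lesssim V$ if $U\le K^{O(1)}V$, and $U\approx V$ if $U\lesssim V\lesssim U$. For subsets of an abelian group, $X\prec Y$ means that $X$ is covered by $K^{O(1)}$ translates of $Y$. Implied constants are absolute unless we say otherwise. By an \emph{approximate group} we mean a finite set $G$ with $0\in G=-G$ and $2G\prec G$. We denote dilates by $t\cdot X$, to distinguish them from sumsets. A set of reals is \emph{$\delta$-separated} if any two of its elements differ by at least $\delta$.

We use three standard facts, for which see \cite[Chapters 2 and 6]{TV}. First, the Pl\"unnecke--Ruzsa inequality says that if either $|X+X|$ or $|X-X|$ is at most $K|X|$, then $|mX-nX|\le K^{m+n}|X|$. Secondly, by Ruzsa's covering lemma, any $X$ is covered by at most $|X+Y|/|Y|$ translates of $Y-Y$. Together these show that $X-X$ is an approximate group whenever $|X-X|\lesssim|X|$. Thirdly, by the Balog--Szemer\'edi--Gowers theorem, a set $X$ with additive energy $\gtrsim|X|^3$ has a subset $X'$ with $|X'|\gtrsim|X|$ and $|X'+X'|\lesssim|X|$.

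\begin{lemma}\label{groups}
Let $G$ be an approximate group, let $\phi$ be a homomorphism on the ambient group, and put $G_\phi=2G\cap\ker\phi$.
\begin{enumerate}
\item[(i)] A translate of $G$ meets any fibre of $\phi$ in a subset of a translate of $G_\phi$. In particular, if $X\prec G$ and $X\subseteq\ker\phi$, then $X\prec G_\phi$.
\item[(ii)] Both $\phi(G)$ and $G_\phi$ are approximate groups, and $|\phi(G)||G_\phi|\approx|G|$.
\item[(iii)] If $Y\prec G$ and $|Y|\gtrsim|G|$, then $G\prec Y-Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two elements of a translate of $G$ in the same fibre differ by an element of $G_\phi$. This gives (i), and hence $2G_\phi\prec G_\phi$ and $|G|\le|\phi(G)||G_\phi|$. For the reverse inequality, note that $3G$ contains $|\phi(G)|$ disjoint translates of $G_\phi$. Part (iii) follows from the covering lemma, as $|G+Y|\lesssim|Y|$.
\end{proof}

We order $\R^2$ lexicographically. A \emph{median} of a finite list is an entry such that at least half of the entries are no larger and at least half are no smaller.

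\begin{lemma}\label{median}
Let $F\subseteq E\subseteq\R^2$, with $|E-E|\lesssim|E|$, $|F|\gtrsim|E|$ and $|F|\ge2$.
\begin{enumerate}
\item[(i)] Let $h^*$ be a median of the differences between consecutive elements of $F$. Then there is $h\in E-E$ with $0<h\le h^*$ such that
\[ |F\cap(F-h)|\gtrsim|E| \quad\text{and}\quad |(E-E)\cap(0,h]|\lesssim1. \]
\item[(ii)] Let $\lambda$ be a linear functional which does not vanish at any point of $F$. Then there is $\rho\ne0$ such that $1\le\lambda(g)/\rho\le2$ for $\gtrsim|E|$ points $g\in F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $H=(E-E)\cap(0,h^*]$. As $g$ runs over the elements of $F$ that are followed by a gap of at least $h^*$, the sets $g+H$ are disjoint. Hence $|H||F|\ll|2E-E|$, and so $|H|\lesssim1$. At least half of the gaps belong to $H$, and we let $h$ be the most frequent of these.

(ii) Let $\tau$ be a median of $|\lambda|$ on $F$. Choose a maximal set $T\subseteq F$ on which the values of $\lambda$ are more than $2\tau$ apart. The translates of $\{g\in F:|\lambda(g)|\le\tau\}$ by elements of $T$ are disjoint, so $|T|\lesssim1$. Thus $\lambda(F)$ is covered by $\lesssim1$ intervals of length $\tau$. One of these contains $\lambda(g)$ for $\gtrsim|E|$ points $g\in F$ with $|\lambda(g)|\ge\tau$, which proves the claim.
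\end{proof}

\begin{lemma}\label{scales}
Let $X_1,\dots,X_n\subseteq\R$ be finite. Suppose that for each $i<n$, the set $X_i$ is $\delta_i$-separated and each of $X_{i+1},\dots,X_n$ has diameter at most $L\delta_i$. Then $|X_1+\dots+X_n|\gg_{n,L}|X_1|\cdots|X_n|$.
\end{lemma}

\begin{proof}
For $i<n$, pass to an $(nL+1)\delta_i$-separated subset of $X_i$ of size $\gg_{n,L}|X_i|$. All the sums are then distinct.
\end{proof}

We also need some properties of the Shannon entropy $\HH$. For finitely supported random variables $Y,Z$ in an abelian group, put
\[ d(Y,Z)=\HH(Y'-Z')-\tfrac12\HH(Y)-\tfrac12\HH(Z), \]
where $Y',Z'$ are independent copies. This quantity is non-negative and symmetric, and satisfies the triangle inequality. We identify a finite set with its uniform distribution. The following are Proposition 1.4 and Lemma 5.1 of \cite{GMT}.

\begin{lemma}\label{entropy}
\textup{(i)} For any homomorphism $\phi$, we have
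\[ d(Y,Z)\ge d(\phi(Y),\phi(Z))+\mathbb{E}_{y,z}\,d\big((Y\,|\,\phi(Y)=y),(Z\,|\,\phi(Z)=z)\big), \]
where $y$ and $z$ are independent and distributed as $\phi(Y)$ and $\phi(Z)$.

\textup{(ii)} There is an absolute constant $\eta>0$ such that $\HH(Y)\le2d(Y,Y)$ whenever $Y$ takes some value with probability at least $1-\eta$.
\end{lemma}

We use Shearer's inequality \cite{CGFS} in the following form. If $T$ is a random subset of $\{1,\dots,n\}$ which contains each index with probability at least $\theta$, then $\theta\,\HH(X_1,\dots,X_n)\le\mathbb{E}_T\,\HH((X_i)_{i\in T})$.

Lastly, we record the upper bounds that we need. Given a finite set $A\subseteq\R$, let $f$ be the Fourier transform of $1_{\sA}$ on the torus dual to the group generated by $\sA$. With Haar probability measure, $\int|f|^{2s}=J_{s,2}(A)$. Let $\Delta(A)$ be the least constant such that
\begin{equation}\label{weak}
\operatorname{meas}\{|f|>t\}\le\Delta(A)|A|^3t^{-6}\quad\text{for all } t>0.
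\end{equation}
The bound $J_{3,2}(A)\ll_\epsilon|A|^{3+\epsilon}$ of \cite[Theorem 1.1]{CDW} gives $\Delta(A)\ll_\epsilon|A|^\epsilon$. By \cite[Theorem 1.1]{DFGGL}, every finitely supported sequence $(c_n)_{n\in\Z}$ satisfies
\begin{equation}\label{dfggl}
\Big\|\sum_n c_ne^{2\pi i(nx+n^2t)}\Big\|_{L^{6,\infty}(\mathbb{T}^2)}\ll\|c\|_{\ell^2}.
\end{equation}
Hence $\Delta(A)\ll1$ when $A\subseteq\Z$. These bounds are not used in the proofs of Theorems \ref{freiman} and \ref{higher}.

\section{Proof of Theorem \ref{main}}

In this section and the next, $N=|A|$. We first pass from the number of solutions to a sumset.

\begin{lemma}\label{bsg}
Let $A\subseteq\R$ and $s\ge4$. Suppose that $J_{s,2}(A)\ge N^{2s-3}/K$ and $\Delta(A)\le K$. Then there is $A'\subseteq A$ with $|A'|\gtrsim N$ and $|4\sA'-4\sA'|\lesssim|A'|^3$, where $\sA'=\{(a,a^2):a\in A'\}$.
\end{lemma}

\begin{proof}
Since $|f|\le N$, we have $\int|f|^8\ge N^5/K$. By \eqref{weak},
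\[ \int_{|f|\le t}|f|^8\le4KN^3t^2. \]
Taking $t=N$ gives $\int|f|^8\lesssim N^5$. Taking $t=N/4K$ shows that at least half of the eighth moment comes from the set where $|f|>N/4K$, and so $\int|f|^{16}\gtrsim N^{13}$. Let $r(x)$ be the number of ways to write $x$ as a sum of four elements of $\sA$. Then
\[ \|r\|_1=N^4,\qquad\|r\|_2^2\lesssim N^5,\qquad\|\hat r\|_4^4\gtrsim N^{13}. \]

Let $L$ be a large fixed power of $K$, and put $X=\{x:N/L\le r(x)\le LN\}$, so that $|X|\le LN^3$. The part of $r$ below $N/L$ has squared $\ell^2$ norm at most $N^5/L$, and the part above $LN$ has $\ell^1$ norm $\lesssim N^4/L$. Since $\|\hat g\|_4^4\le\|g\|_1^2\|g\|_2^2$ for any $g$, removing these two parts reduces $\|\hat r\|_4$ by a factor of at most $2$. Hence $X$ has additive energy $\gtrsim N^9$, and so there is $X'\subseteq X$ with $|X'|\approx|X'+X'|\approx N^3$.

There are $\gtrsim N^4$ quadruples in $\sA^4$ whose sum lies in $X'$. Fixing three of the summands, we find a translate of $X'$ containing $\gtrsim N$ points of $\sA$. Let $\sA'$ be the set of these points, and apply the Pl\"unnecke--Ruzsa inequality to $X'$.
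\end{proof}

The main work lies in the next two lemmas.

\begin{lemma}\label{first}
Let $A\subseteq\R$ satisfy $|4\sA-4\sA|\le KN^3$. Then $|A+A|\lesssim N$. Moreover, there are approximate groups $B,D\subseteq\R$ with $A\prec B$, $|B|\approx N$ and $|D|\lesssim N^2$, such that $b\cdot B\prec D$ for every $b\in B$. If $A\subseteq\Z$, then we may take $B,D\subseteq\Z$.
\end{lemma}

\begin{lemma}\label{second}
Let $B,D\subseteq\Z$ be approximate groups with $|D|\lesssim|B|^2$, such that $b\cdot B\prec D$ for every $b\in B$. Then $B\prec P$ for some arithmetic progression $P$ of length $|B|$.
\end{lemma}

These lemmas give Theorem \ref{freiman}, once we cut $P$ into $\lesssim1$ progressions of length at most $N$. To prove Theorem \ref{main}, apply Lemma \ref{bsg} with $K=\max(\alpha^{-1},\Delta(A))\ll\alpha^{-1}$, and then apply Theorem \ref{freiman} to $A'$. One of the resulting progressions contains $\gtrsim N$ elements of $A$, and we extend it to have length $N$.

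\section{Proof of Lemma \ref{first}}

Write $A=\{a_1<\dots<a_N\}$ and $\gamma(a)=(a,a^2)$. The consecutive differences of $\sA$ are the vectors
\begin{equation}\label{edges}
e_i=\gamma(a_{i+1})-\gamma(a_i)=(a_{i+1}-a_i)(1,\,a_i+a_{i+1})\quad(1\le i<N),
\end{equation}
and their slopes are strictly increasing. The lemma is trivial for bounded $N$, so we assume that $N\ge4$.

\begin{lemma}\label{squeeze}
We have $|3\sA-\sA|\gg N^3$. Moreover, there is a set $E\subseteq\{e_1,\dots,e_{N-1}\}$ with $|E|\gg N$ and $|E-E|\ll N^{-2}|4\sA-2\sA|$.
\end{lemma}

\begin{proof}
For $i<j$, put
\[ Q_{ij}=[-1,1]e_i+[-1,1]e_j,\qquad\Pi_{ij}=\gamma(a_i)+\gamma(a_j)+[0,1]e_i+[0,1]e_j. \]
Let $\varphi$ be the piecewise linear function which agrees with $x^2$ on $A$. Then $\Pi_{ij}$ is the image of the rectangle $[a_i,a_{i+1}]\times[a_j,a_{j+1}]$ under the map $(x,y)\mapsto(x+y,\varphi(x)+\varphi(y))$. If $(x,y)$ lies in this rectangle, then $x\le a_{i+1}\le y$, and so moving $x$ and $y$ apart while keeping $x+y$ fixed strictly increases $\varphi(x)+\varphi(y)$. The map is therefore injective on the union of the rectangles, and each point lies in at most four of the $\Pi_{ij}$.

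For each $y\in Q_{ij}$ there is a vertex $c\in2\sA$ of $\Pi_{ij}$ with $c+y\in\Pi_{ij}$. Given the point $c+y$, there are at most $16$ choices for $(i,j,c)$. Thus every finite set $Y\subseteq\R^2$ satisfies
\begin{equation}\label{tiles}
\sum_{i<j}|Y\cap Q_{ij}|\le16|Y+2\sA|.
\end{equation}

Let $E_0=\{e_1,\dots,e_{N-1}\}$. Given three elements of $E_0$, choose the pair $e_i,e_j$ among them which maximises $|\det(e_i,e_j)|$. By Cramer's rule, the third element lies in $Q_{ij}$. Hence
\[ \sum_{i<j}|E_0\cap Q_{ij}|\ge\binom{N-1}{3}, \]
and the first claim follows from \eqref{tiles}. We also see that $\gg N^2$ pairs satisfy $|E_0\cap Q_{ij}|\gg N$. By \eqref{tiles} with $Y=E_0-E_0$, one of these pairs has
\[ |(E_0-E_0)\cap Q_{ij}|\ll N^{-2}|4\sA-2\sA|. \]
The lines $\R e_i$ and $\R e_j$ cut $Q_{ij}$ into four quadrants. Let $E$ be the part of $E_0$ in the most populous one. Then $E-E\subseteq Q_{ij}$, as required.
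\end{proof}

So far we have used only the convexity of the parabola. Its equation enters through the fact that the slopes in \eqref{edges} belong to $A+A$, which we exploit by means of the next lemma. Let $\pi$ be the projection to the first coordinate. A \emph{column} of a planar set is a non-empty intersection of that set with a vertical line.

\begin{lemma}\label{slopes}
There is an absolute constant $l$ with the following property. Let $E\subseteq(0,\infty)\times\R$ satisfy $|E-E|\lesssim|E|$, and suppose that $\psi(u,v)=v/u$ is injective on $E$. Put $S=\psi(E)$ and $M=|\pi(E)|$. Then
\[ |l(S-S)|\gtrsim|E|M^3. \]
\end{lemma}

\begin{proof}
We may assume that $M$ exceeds any fixed power of $K$, and we may rescale the first coordinate freely.

\emph{Case 1: each column is a single point.} We must show that $|l(S-S)|\gtrsim M^4$. Fix an even integer $m$ such that $\sum1/(j+2)\ge8$, where the sum is over even $j$ with $2\le j\le m$.

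By Lemma \ref{median}(ii) and rescaling, there is a set $F_0\subseteq E$ of size $\gtrsim M$ on which $1\le u\le2$. Apply Lemma \ref{median}(i) repeatedly, setting $F_i=F_{i-1}\cap(F_{i-1}-h_i)$ for $1\le i\le2m+1$. Write $h_i=(s_i,t_i)$, so that $0<s_i\le1$, and put $h_T=\sum_{i\in T}h_i$ and $s_T=\sum_{i\in T}s_i$. The set $F=F_{2m+1}$ has size $\gtrsim M$, and $g+h_T\in F_0$ for every $g\in F$ and every set $T$ of indices. Moreover,
\begin{equation}\label{sparse}
\text{any interval of length $s_i$ contains $\lesssim1$ elements of $\pi(E)$.}
\end{equation}

Each functional $\lambda_i(u,v)=t_iu/s_i-v$ vanishes at no more than one point of $E$. Discarding these points and using Lemma \ref{median}(ii) to shrink $F$, we may assume that $1\le\lambda_i/\rho_i\le2$ on $F$ for each $i$. We keep $m+1$ indices for which the $\rho_i$ have the same sign. After reflecting the second coordinate if necessary, this sign is positive. Relabel these indices as $0,1,\dots,m$, so that $\rho=\rho_0$ is the largest of the $\rho_i$ and $s_1\ge\dots\ge s_m$.

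For non-empty $T\subseteq\{0,\dots,m\}$ and $g=(u,v)\in F$, define
\[ \Phi_T(g)=\sum_{T'\subseteq T}(-1)^{|T\setminus T'|}\psi(g+h_{T'}),\qquad\phi_T(g)=\frac{(-1)^{|T|-1}\Phi_T(g)}{\prod_{i\in T}s_i}. \]
Note that $\Phi_T(g)\in2^m(S-S)$, and that $\phi_{\{i\}}(g)=\lambda_i(g)/(u(u+s_i))$. If $|T|\ge2$, then the same alternating sum annihilates the linear function $v=u\psi$. Writing $u+s_{T'}=u+s_T-s_{T\setminus T'}$ in that sum, we obtain
\[ (u+s_T)\Phi_T+\sum_{i\in T}s_i\Phi_{T\setminus\{i\}}=0, \]
which is to say that
\begin{equation}\label{recursion}
(u+s_T)\phi_T=\sum_{i\in T}\phi_{T\setminus\{i\}}.
\end{equation}
Since $1\le u+s_T\le2$, induction on $|T|$ shows that $0<\phi_T\ll\rho$ on $F$, and that $\phi_T\gg\rho$ when $0\in T$.

Let $j$ be even with $2\le j\le m$, and put $T_j=\{0,\dots,j\}$ and $P_j=s_1\cdots s_j$. Divide $\R$ into intervals of length $\rho s_1$. By \eqref{recursion}, if we know which intervals contain the $j+2$ numbers $\phi_{T_j}(g)$ and $\phi_{T_j\setminus\{i\}}(g)$, then we know $u$ up to an error $O(s_1)$. By \eqref{sparse}, this leaves $\lesssim1$ choices for $g$. Therefore one of these $j+2$ functions, say $\phi_T$, takes $\gtrsim M^{1/(j+2)}$ values which are $\rho s_1$-separated.

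For this $T$ we have $\prod_{i\in T}s_i=s_0^{\omega_j}P$, with $\omega_j\in\{0,1\}$ and $P_j\le P\le P_{j-1}$. The corresponding values of $\Phi_T$ thus form a set $X_j\subseteq2^m(S-S)$ of size $\gtrsim M^{1/(j+2)}$, which is $\rho s_0^{\omega_j}s_1P_j$-separated and has diameter $O(\rho s_0^{\omega_j}P_{j-1})$. If $j'\ge j+2$, then $P_{j'-1}\le s_1P_j$. Hence Lemma \ref{scales} applies to those $X_j$ which share a given value of $\omega_j$. For one of the two values, the exponents $1/(j+2)$ add up to at least $4$. So $|l_0(S-S)|\gtrsim M^4$, where $l_0=m2^m$.

\emph{Case 2: the general case.} If $|E|<4M$, we keep one point from each column and apply Case 1. Suppose then that $|E|\ge4M$. Translating a column by one point from each column gives disjoint subsets of $E+E$, so every column has $\lesssim|E|/M$ points. Similarly, translating a largest column by one point from each column of $E-E$ shows that $|\pi(E)-\pi(E)|\lesssim M$.

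Only $M-1$ of the consecutive differences of $E$ are not vertical, so their median is vertical. Lemma \ref{median}(i) therefore gives $h=(0,t)$ with $t>0$ such that $|E\cap(E-h)|\gtrsim|E|$, and such that any vertical segment of length $t$ contains $\lesssim1$ points of $E$. By Lemma \ref{median}(ii) and rescaling, there is $F\subseteq E\cap(E-h)$ with $|F|\gtrsim|E|$ on which $1\le u\le2$. Then $|\pi(F)|\gtrsim M$.

We apply Case 1 to $\pi(F)\times\{t\}$. Its slopes $t/u=\psi(g+h)-\psi(g)$ lie in $(S-S)\cap[0,t]$. We obtain a set
\[ Y\subseteq2l_0(S-S)\cap[-l_0t,l_0t]\quad\text{with}\quad|Y|\gtrsim M^4. \]
Finally, some column of $F$ has $\gtrsim|E|/M$ points, and its slopes include a $t$-separated set of size $\gtrsim|E|/M$. By Lemma \ref{scales}, $|S+Y|\gtrsim|E|M^3$. We may thus take $l=2l_0+1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{first}]
The set $G=4\sA-4\sA$ is the difference set of $3\sA-\sA$. By Lemma \ref{squeeze}, it is an approximate group with $|G|\approx N^3$. Put
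\[ B_0=\pi(G)=4A-4A,\qquad D_0=\{y:(0,y)\in2G\}. \]
By Lemma \ref{groups}, these are approximate groups, and $|B_0||D_0|\approx N^3$.

Let $E$ be the set from Lemma \ref{squeeze}, so that $|E|\gg N$ and $|E-E|\lesssim N$, and put $M=|\pi(E)|$. The slopes of $E$ lie in $A+A$, so their differences lie in $B_0$. Lemma \ref{slopes} now gives
\begin{equation}\label{lower}
|B_0|\gtrsim NM^3.
\end{equation}

For an upper bound, take a column of $E$ with $L\gg N/M$ points, and let $A^*$ be the set of $a_i$ for which $e_i$ lies in this column. If $d$ is the first coordinate of the column, then these vectors are $(d,2da_i+d^2)$. Hence $M|A^*-A^*|\le|2E-E|\lesssim N$, and so $|3A^*-A^*|\lesssim L$. Let $\sA^*=\gamma(A^*)$. Each column of $3\sA^*-\sA^*$ has at most $|D_0|$ points, so Lemma \ref{squeeze} gives
\[ L^3\ll|3\sA^*-\sA^*|\lesssim L|D_0|. \]
(The first inequality is trivial if $L<4$.) Thus $|D_0|\gtrsim N^2/M^2$, and $|B_0|\lesssim NM^2$. Comparing this with \eqref{lower}, we conclude that $M\lesssim1$. Therefore $|B_0|\approx N$ and $|D_0|\approx N^2$. In particular, $|A+A|\lesssim N$.

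Now write $A_h=A\cap(A-h)$, and let $H$ be the set of $h$ for which $|A_h|\ge N^2/(2|A-A|)$. Since $\sum_h|A_h|=N^2$, we have $|H|\ge N/2$. For $x,x'\in A_h$,
\[ \gamma(x+h)-\gamma(x)-\gamma(x'+h)+\gamma(x')=(0,2h(x-x')). \]
So $h\cdot(A_h-A_h)\subseteq D$, where $D=\frac12\cdot D_0$. If $h\in H$, then $B_0\prec A_h-A_h$ by Lemma \ref{groups}(iii), and hence $h\cdot B_0\prec D$. The set $B=H-H\subseteq B_0$ is an approximate group, and $A\prec B_0\prec B$. For $b=h-h'\in B$ with $h,h'\in H$, we have $b\cdot B\subseteq h\cdot B_0-h'\cdot B_0\prec D$. Lastly, if $A\subseteq\Z$, then $D\subseteq\Z$ because $a^2\equiv a\pmod2$.
\end{proof}

\section{Proof of Lemma \ref{second}}

In this section $N=|B|$, and we may assume that $N$ exceeds any fixed power of $K$. For $n\ge1$, let $[X]_n$ be the number of residue classes modulo $n$ which meet $X$, and put $B_n=2B\cap n\Z$ and $D_n=2D\cap n\Z$. By Lemma \ref{groups},
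\begin{equation}\label{index}
|B_n|[B]_n\approx N,\qquad|D_n|[D]_n\approx|D|.
\end{equation}
We will use freely that $x\cdot2B\prec D$ for all $x\in4B$, and that $B_n\ne\{0\}$ whenever $[B]_n<N$.

We first remove common factors. Let $\eta$ be as in Lemma \ref{entropy}. Call a finite set $Y\subseteq\Z$ \emph{spread} if $|Y|=1$ or if, with $q=\gcd(Y-Y)$, no residue class modulo $q\varpi$ contains more than $(1-\eta)|Y|$ elements of $Y$, for any prime $\varpi$. The following proof is modelled on that of \cite[Theorem 1.6]{GMT}.

\begin{lemma}\label{spread}
For any finite, non-empty $Y,Z\subseteq\Z$, there is a spread set $Y'\subseteq Y$ with $\log(|Y|/|Y'|)\le4d(Y,Z)$.
\end{lemma}

\begin{proof}
We use induction on $|Y|$. If $Y$ is spread, take $Y'=Y$. Otherwise, let $\phi$ be reduction modulo some $q\varpi$ for which the definition fails. By Lemma \ref{entropy}(ii) and the triangle inequality, $\HH(\phi(Y))\le4d(\phi(Y),\phi(Z))$. Write $Y_y$ and $Z_z$ for the fibres of $\phi$ in $Y$ and $Z$. Since $\HH(\phi(Y))=\mathbb{E}_y\log(|Y|/|Y_y|)$, Lemma \ref{entropy}(i) gives
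\[ \mathbb{E}_{y,z}\big(\log(|Y|/|Y_y|)+4d(Y_y,Z_z)\big)\le4d(Y,Z). \]
Choose $y,z$ for which the expression in brackets is at most its mean. The definition of $q$ ensures that $|Y_y|<|Y|$, so we may apply the induction hypothesis to $Y_y$ and $Z_z$.
\end{proof}

As $d(B,B)\le\log(|2B|/|B|)$, there is a spread set $Y\subseteq B$ with $|Y|\gtrsim N$. Let $q=\gcd(Y-Y)$. By Lemma \ref{groups}, we have $B\prec Y-Y\subseteq B_q$, and the sets $q^{-1}\cdot B_q$ and $q^{-2}\cdot D_{q^2}$ satisfy the hypotheses of Lemma \ref{second}. It suffices to prove the lemma for these sets, which we rename $B$ and $D$, again writing $N=|B|$. Taking $\xi=(y-y')/q$ with $y,y'$ independent and uniform in $Y$, we obtain a random element $\xi$ of $B$ such that
\begin{equation}\label{xi}
\max_x\mathbb{P}(\xi=x)\lesssim1/N,\qquad\mathbb{P}(\varpi\nmid\xi)\ge\eta\ \text{ for every prime }\varpi.
\end{equation}

\begin{lemma}\label{sub}
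If $B_n\ne\{0\}$ and $B_{n'}\ne\{0\}$, then $[D]_{nn'}\lesssim[B]_n[B]_{n'}$.
\end{lemma}

\begin{proof}
Let $x$ be the smallest gap between elements of $B_n$, and let $y=\max B_{n'}$. The set $y\cdot B_n$ is $xy$-separated, while $x\cdot B_{n'}\subseteq[-xy,xy]$. So $W=y\cdot B_n+x\cdot B_{n'}$ has $\gg|B_n||B_{n'}|$ elements. Since $W\prec D$ and $W\subseteq nn'\Z$, we have $W\prec D_{nn'}$. The claim now follows from \eqref{index} and the bound $|D|\lesssim N^2$.
\end{proof}

Our next lemma shows that $B$ almost fills the residue classes modulo a prime of about its own size.

\begin{lemma}\label{prime}
If $p$ is a prime with $N/8\le p<N$, then $[B]_p\gtrsim N$, and hence $|B_p|\lesssim1$.
\end{lemma}

\begin{proof}
By \eqref{xi}, some element of $B$ is coprime to $p$. Multiplying by it, we see that
\begin{equation}\label{unit}
[B]_{p^i}\lesssim[D]_{p^i}\quad\text{for all } i\ge0.
\end{equation}
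Let $c_0$ be a large absolute constant, and let $j\ge1$ be minimal with $[B]_{p^j}>K^{c_0}$. If $j\ge2$, then \eqref{unit} and Lemma \ref{sub} give
\begin{equation}\label{small}
[B]_{p^j}\lesssim[B]_p[B]_{p^{j-1}}\le K^{2c_0}.
\end{equation}
If $j=1$, then $[B]_p\le p$. In either case $[B]_{p^j}<N$, so $B_{p^i}\ne\{0\}$ for all $i\le j$.

Call $t\in\Z_{(p)}$ a \emph{ratio} if $t=y/x$ with $x,y\in2B$ and $p^j\nmid x$. We claim that there is an absolute constant $c_1$, independent of $c_0$, such that for every ratio $t$,
\begin{equation}\label{good}
[B+t'\cdot B]_{p^j}\le K^{c_1}[B]_{p^j}\quad\text{for } t'\in\{t,t+1\}.
\end{equation}
Indeed, let $p^i$ be the exact power of $p$ dividing $x$, so that $i<j$. The integer $t'x$ lies in $4B\cap p^i\Z$, and therefore $x\cdot(B+t'\cdot B)\prec D_{p^i}$. Using \eqref{index}, and then Lemma \ref{sub} and \eqref{unit}, we get
\[ [B+t'\cdot B]_{p^j}\lesssim[D_{p^i}]_{p^{i+j}}\lesssim\frac{|D_{p^i}|}{|D_{p^{i+j}}|}\approx\frac{[D]_{p^{i+j}}}{[D]_{p^i}}\lesssim[B]_{p^j}. \]
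This proves the claim, and we take $c_0=c_1+1$.

If $t$ is a ratio, then $[B+(t+1)\cdot B]_{p^j}<[B]_{p^j}^2$ by \eqref{good}. So there are $x',y'\in2B$ with $p^j\nmid x'$ and $(t+1)x'\equiv y'\pmod{p^j}$. Then $y'/x'$ is a ratio which is congruent to $t+1$ modulo $p$. Since $0$ is a ratio, every residue class modulo $p$ contains a ratio. The class of $y/x$ is determined by $x$ and $y$ modulo $p^j$, so $p\le[2B]_{p^j}^2$. As $N$ is large, this is incompatible with \eqref{small}. Thus $j=1$.

Put $n=[B]_p$. We now know that $[B+t\cdot B]_p\le K^{c_1}n$ for every $t\in\mathbb{F}_p$. Summed over all $t$, the congruence $y_1+tx_1\equiv y_2+tx_2$ has at most $pn^2+n^4$ solutions in the image of $B$. By the Cauchy--Schwarz inequality, some $t$ has $[B+t\cdot B]_p\ge\frac12\min(n^2,p)$. Since $n>2K^{c_1}$, it follows that $n\gtrsim p$.
\end{proof}

We can now show that a multiple of $p$ in $2B$ has hardly any other factors, apart from those which it shares with much of $B$.

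\begin{lemma}\label{cofactor}
Let $p$ be as in Lemma \ref{prime}, and let $b\in B_p$ be positive. Then $[B]_{b/p}\lesssim1$.
\end{lemma}

\begin{proof}
Fix $x_0\in B$ with $p\nmid x_0$, and let $n$ be the largest divisor of $b$ coprime to $x_0$. Then $p\mid n$. We first prove that
\begin{equation}\label{part}
[B]_{n/p}\lesssim1.
\end{equation}
Let $\bar B$ and $\bar D$ be the images of $B$ and $D$ in $\Z/n\Z$. Since $b\in B_n$, Lemma \ref{sub} with $n'=1$ gives $|\bar D|\lesssim N$. If $x\in2B$ and $p\nmid x$, then $x\cdot\bar B\prec\bar D$ and $|x\cdot\bar B|\ge[B]_p\gtrsim N$. Hence $\bar D\prec x\cdot\bar B$, by Lemma \ref{groups}(iii).

Call an integer $m$ \emph{admissible} if $mx\equiv y\pmod n$ for some $x,y\in2B$ with $p\nmid x$. For such an $m$,
\[ mx_0\cdot\bar B\prec m\cdot\bar D\prec mx\cdot\bar B=y\cdot\bar B\prec\bar D\prec x_0\cdot\bar B. \]
As $x_0$ is invertible modulo $n$, we get $m\cdot\bar B\prec\bar B$. The implied constant here does not depend on $m$. It follows that $(m+1)\cdot\bar B\prec\bar B$, so a single translate of $\bar B$ contains $(m+1)x$ for $\gtrsim N$ elements $x\in B$. Each class modulo $p$ contains at most $|B_p|\lesssim1$ elements of $B$, so two of these $x$ are incongruent modulo $p$. Their difference shows that $m+1$ is admissible.

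Since $0$ is admissible, so is $p$, and therefore $p\cdot\bar B\prec\bar B$. But a translate of $\bar B$ contains at most $|B_p|\lesssim1$ multiples of $p$. Hence $[B]_{n/p}=|p\cdot\bar B|\lesssim1$, which is \eqref{part}.

Now put $u=b/p$, and let $X$ be uniform on $B$. The residue of $X$ modulo $u$ is the tuple of its residues modulo the maximal prime powers dividing $u$. Let $T$ be the random set of primes $\varpi\mid u$ with $\varpi\nmid\xi$, except that $T$ is empty if $p\mid\xi$. By \eqref{xi} and the bound $|B_p|\lesssim1$, each prime divisor of $u$ lies in $T$ with probability at least $\eta/2$. By \eqref{part} with $x_0=\xi$, the residues indexed by $T$ always have joint entropy $O(\log K)$. Shearer's inequality gives $\HH(X\bmod u)\ll\log K$. Thus some class modulo $u$ contains $\gtrsim N$ elements of $B$, so $|B_u|\gtrsim N$, and the lemma follows from \eqref{index}.
\end{proof}

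\begin{proof}[Proof of Lemma \ref{second}]
By Bertrand's postulate, there are distinct primes $p,p'\in[N/8,N)$. As they are smaller than $N$, we can choose positive elements $b=pu\in B_p$ and $b'=p'u'\in B_{p'}$. By symmetry, we may assume that $u\ge u'$. Lemma \ref{cofactor} gives $[B]_u\lesssim1$ and $[B]_{u'}\lesssim1$. Since $[B]_p\gtrsim N$, the prime $p$ does not divide $u'$, and so it does not divide $b'$. Hence the set $W=b\cdot B+b'\cdot B$ satisfies
\[ |W|\ge N[B]_p\gtrsim N^2. \]
As $W\prec D$, Lemma \ref{groups}(iii) gives $D\prec W-W$. Let $R=\max B$. Then
\[ R\cdot B\prec D\prec W-W\subseteq[-4NuR,4NuR]. \]
Dividing by $R$, we see that $B$ is covered by $\lesssim1$ intervals of length $8Nu$. It is also covered by $\lesssim1$ residue classes modulo $u$. Therefore $B\prec\{u,2u,\dots,Nu\}$.
\end{proof}

\section{Variants and Further Applications}

We begin with the two remaining theorems from the introduction. Once more, $N=|A|$.

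\begin{proof}[Proof of Theorem \ref{real}]
Apply Lemma \ref{bsg} with $K=\max(\alpha^{-1},\Delta(A))$, and then apply Theorem \ref{freiman}. This gives $A'\subseteq A$ with $|A'|\gtrsim N$ and $|A'+A'|\lesssim N$, and we may assume that all elements of $A'$ have the same sign. By Solymosi's inequality \cite{So}, the equation $a_1a_2=a_3a_4$ has $O(|A'+A'|^2\log2N)$ solutions in $A'$. The Cauchy--Schwarz inequality now shows that $|A'A'|$ and $|A'/A'|$ are both $\gtrsim N^2/\log2N$. Since $\Delta(A)\ll_\epsilon N^\epsilon$, the result follows on rescaling $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
Here implied constants may depend on $k$, and we may assume that $N$ exceeds any fixed power of $K$. Fix $3\le j\le k$. We claim that $j2^{j-1}(\sA_k-\sA_k)$ contains $\gtrsim N^j$ vectors whose first $j-1$ coordinates vanish and whose $j$th coordinates are distinct.

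Given $F\subseteq A$ with $|F|\gtrsim N$, we can pass to a subset of size $\gtrsim N$ in two ways. First, Lemma \ref{median}(i) provides $h>0$ and an $h$-separated subset of $F\cap(F-h)$. Secondly, let $H$ be the most frequent difference between the top and bottom thirds of $F$, so that $|F\cap(F-H)|\gtrsim N$. The middle third has diameter at most $H$, so the covering lemma gives $A\prec[-H,H]$. We thus obtain a subset of $F\cap(F-H)$ of diameter at most $H$.

Performing each operation $j-1$ times, we find positive numbers $h_i,H_i$, for $1\le i<j$, and a set $F$ with $|F|\gtrsim N$. For every $i$, this set is $h_i$-separated and has diameter at most $H_i$, and in particular $h_i\le H_i$. Moreover, adding any subset of these $2j-2$ numbers to an element of $F$ gives an element of $A$. Fix $x_0\in F$, and for $0\le i<j$ put
\[ w_i=j!\,h_1\cdots h_iH_{i+1}\cdots H_{j-1}. \]
Take the $(j-1)$-fold difference of $(x,\dots,x^k)$ with increments $h_1,\dots,h_i$, $H_{i+1},\dots,H_{j-1}$, and subtract its value at $x_0$ from its value at $x\in F$. The result lies in $2^{j-1}(\sA_k-\sA_k)$. Its first $j-1$ coordinates vanish, and its $j$th coordinate is $w_i(x-x_0)$. The $w_i$ are non-increasing and $w_iH_i=w_{i-1}h_i$, so Lemma \ref{scales} gives
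\[ |w_0\cdot F+\dots+w_{j-1}\cdot F|\gtrsim N^j. \]
This proves the claim.

Since $l=4+\sum_{j=3}^kj2^{j-1}$, examining the coordinates in turn shows that
\[ |l\sA_k-l\sA_k|\gtrsim|4\sA-4\sA|\,N^{3+4+\dots+k}. \]
Hence $|4\sA-4\sA|\lesssim N^3$, and Theorem \ref{freiman} applies.
\end{proof}

Together with \eqref{dfggl}, which gives $J_{s,2}(A)\ll|A|^{2s-3}$, Theorem \ref{main} may be restated as an upper bound. There is an absolute constant $c>0$ such that for all $s\ge4$ and all finite, non-empty $A\subseteq\Z$,
\begin{equation}\label{upper}
J_{s,2}(A)\ll|A|^{2s-3}\max_{|P|=|A|}\Big(\frac{|A\cap P|}{|A|}\Big)^{c},
\end{equation}
where $P$ runs over arithmetic progressions. For example, a progression of length $N$ contains at most $N^{2/3+o(1)}$ squares \cite{BGP}. So for $s\ge4$, the system
\[ \sum_{i=1}^s(x_i^2-y_i^2)=\sum_{i=1}^s(x_i^4-y_i^4)=0 \]
has $O(N^{2s-3-c/4})$ solutions with variables in any set of $N$ natural numbers. The bound \eqref{upper} also has a weighted form, which refines the periodic Strichartz inequality throughout the supercritical range.

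\begin{theorem}\label{strichartz}
For each $p>6$ there is $\theta>0$ with the following property. If the sequence $(c_n)_{n\in\Z}$ has at most $N$ non-zero terms, then
\[ \Big\|\sum_nc_ne^{2\pi i(nx+n^2t)}\Big\|_{L^p(\mathbb{T}^2)}\ll_pN^{1/2-3/p}\,\|c\|_{\ell^2}^{1-\theta}\,\sup_{|P|=N}\|c\|_{\ell^2(P)}^{\theta}, \]
where the supremum is over arithmetic progressions.
\end{theorem}

\begin{proof}
Normalise so that $\|c\|_{\ell^2}=1$, and call the supremum $\mu=\sup_P\|c\|_{\ell^2(P)}$. Consider first $p=8$. For dyadic $\lambda$, the set $A_\lambda=\{n:\lambda<|c_n|\le2\lambda\}$ has size at most $\min(N,\lambda^{-2})$, and it meets any progression of length $N$ in at most $\mu^2/\lambda^2$ points. We may assume that the constant in \eqref{upper} is at most $1$, and we denote it by $8\kappa$. The terms indexed by $A_\lambda$ then have $L^8$ norm at most
\[ 2\lambda J_{4,2}(A_\lambda)^{1/8}\ll\mu^{2\kappa}\lambda^{1-2\kappa}\min(N,\lambda^{-2})^{5/8-\kappa}. \]
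Summing over $\lambda$ gives $O(\mu^{2\kappa}N^{1/8})$, as required. For any $p_0>6$, the bound $O_{p_0}(N^{1/2-3/p_0})$ in $L^{p_0}$ follows from \eqref{dfggl} and the trivial bound $N^{1/2}$ in $L^\infty$. H\"older's inequality now gives the result for every $p>6$.
\end{proof}

We end with two questions that our method leaves open. For $k\ge3$, one expects the consecutive differences of an extremal set $\sA_k$ to lie in an approximate group of size about $N^{k(k-1)/2}$. They would then be too sparse for Lemma \ref{slopes} to apply. We still believe the following.

\begin{Conjecture}
Let $k\ge3$ and $s>k(k+1)/2$. Then Theorem \ref{main} holds with the hypothesis $J_{s,k}(A)\ge\alpha|A|^{2s-k(k+1)/2}$, for some $C$ depending on $s$ and $k$.
\end{Conjecture}

For real sets, the natural examples for Theorem \ref{freiman} are affine images of boxes in rings of algebraic integers. Number fields of growing degree, such as those used to disprove the sum-product conjecture over $\R$ in \cite{BSSZ}, have to be allowed. In view of Lemma \ref{first}, showing that these are essentially the only examples reduces to finding an analogue of Lemma \ref{second} over $\R$.

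\begin{thebibliography}{99}

\bibitem{BSSZ} T.~F. Bloom, W.~Sawin, C.~Schildkraut and D.~Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BGP} E.~Bombieri, A.~Granville and J.~Pintz, \emph{Squares in arithmetic progressions}, Duke Math. J. \textbf{66} (1992), 369--385.

\bibitem{BDG} J.~Bourgain, C.~Demeter and L.~Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{BKT} J.~Bourgain, N.~Katz and T.~Tao, \emph{A sum-product estimate in finite fields, and applications}, Geom. Funct. Anal. \textbf{14} (2004), 27--57.

\bibitem{CGFS} F.~R.~K. Chung, R.~L. Graham, P.~Frankl and J.~B. Shearer, \emph{Some intersection theorems for ordered sets and graphs}, J. Combin. Theory Ser. A \textbf{43} (1986), 23--37.

\bibitem{CDW} A.~Cushman, C.~Demeter and S.~Wu, \emph{Near optimal three-fold additive energy bound for points on convex curves}, arXiv:2608.12316.

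\bibitem{DFGGL} Y.~Deng, C.~Fan, S.~Guo, Z.~Guo and Y.~Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.

\bibitem{GMT} B.~Green, F.~Manners and T.~Tao, \emph{Sumsets and entropy revisited}, arXiv:2306.13403.

\bibitem{GKZ} L.~Guth, N.~H. Katz and J.~Zahl, \emph{On the discretized sum-product problem}, Int. Math. Res. Not. IMRN (2021), 9769--9785.

\bibitem{HRR} B.~Hanson, O.~Roche-Newton and M.~Rudnev, \emph{Higher convexity and iterated sum sets}, arXiv:2005.00125.

\bibitem{Mu1} A.~Mudgal, \emph{Arithmetic combinatorics on Vinogradov systems}, arXiv:2001.08312.

\bibitem{Mu2} A.~Mudgal, \emph{Diameter free estimates for the quadratic Vinogradov mean value theorem}, arXiv:2008.09247.

\bibitem{RSSS} I.~Ruzsa, G.~Shakan, J.~Solymosi and E.~Szemer\'edi, \emph{On distinct consecutive differences}, arXiv:1910.02159.

\bibitem{SS} A.~Sheffer and O.~Silier, \emph{A structural Szemer\'edi--Trotter theorem for Cartesian products}, Discrete Comput. Geom. \textbf{71} (2024), 646--666.

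\bibitem{So} J.~Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. \textbf{222} (2009), 402--408.

\bibitem{Ta} T.~Tao, \emph{The sum-product phenomenon in arbitrary rings}, Contrib. Discrete Math. \textbf{4} (2009), 59--82.

\bibitem{TV} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\bibitem{Wo} T.~D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. (3) \textbf{118} (2019), 942--1016.

\end{thebibliography}

\end{document}
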